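# The low Mach number limit with no-slip walls and ill-prepared data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the full compressible Navier–Stokes equations in a smooth bounded domain of $\mathbb R^3$, with no-slip walls, large temperature variations and ill-prepared data. We prove that strong solutions exist and are uniformly bounded on a time interval independent of the Mach number $\varepsilon$. For a generic initial temperature, the acoustic waves are damped on the time scale $\sqrt\varepsilon$, and a subsequence converges strongly to a solution of the low Mach number system. We also treat the isentropic equations. The proof builds on the Stokes lifting that Gu, Jiang, Ju and Ou introduced for well-prepared data.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded connected domain with smooth boundary and outer normal $n$. Write $\dot f=f_t+u\cdot\nabla f$. We study
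$$
\begin{gathered}
\dot\rho+\rho\operatorname{div}u=0,\qquad \rho\dot u+\varepsilon^{-2}\nabla p=Lu,\qquad p=\rho\theta,\\
c_v\rho\dot\theta+p\operatorname{div}u=\kappa\Delta\theta+\varepsilon^2\mathbb S(u):\nabla u,\qquad u|_{\partial\Omega}=0,\quad \partial_n\theta|_{\partial\Omega}=0 .
\end{gathered}\tag{1.1}
$$
Here $\mathbb S(u)=\mu(\nabla u+\nabla u^{\mathsf T})+\lambda(\operatorname{div}u)I$ and $L=\operatorname{div}\mathbb S$. The constants satisfy $\mu,\kappa,c_v>0$ and $2\mu+3\lambda\ge0$. Put $c_p=c_v+1$, $\gamma=c_p/c_v$ and $p=1+\varepsilon q$. The formal limit, with the same boundary conditions, is
$$
\begin{gathered}
\bar\rho\bar\theta=1,\qquad c_p\bar\rho(\bar\theta_t+\bar u\cdot\nabla\bar\theta)=\kappa\Delta\bar\theta=c_p\operatorname{div}\bar u,\\
(\bar\rho\bar u)_t+\operatorname{div}(\bar\rho\bar u\otimes\bar u)+\nabla\Pi=L\bar u .
\end{gathered}\tag{1.2}
$$

Data are *ill-prepared* if $(u_0,q_0,\theta_0)$ are merely bounded. They generate sound waves of amplitude one and frequency $1/\varepsilon$. At a no-slip wall these waves create a layer of width $\sqrt\varepsilon$, in which $\nabla u$ is expected to have size $\varepsilon^{-1/2}$. The usual uniform estimates rely on a Lipschitz bound for $u$, so they do not apply.

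### Previous results

* **No boundary.** Alazard [Al] proved uniform estimates for (1.1) with ill-prepared data, and convergence in the whole space.
* **Slip walls, ill-prepared data.** Uniform estimates are due to Masmoudi–Rousset–Sun [MRS] and Ou–Yang [OY] for isentropic flow, to Ou–Wang [OW] for stratified isentropic flow, and to Sun [Su] for the full system.
* **No-slip walls, well-prepared data.** Gu–Jiang–Ju–Ou [GJJO] justified the limit from (1.1) to (1.2) when $u_t(0)$ and $q_t(0)$ are bounded. They take $c_v=1$, $\kappa<4\mu+2\lambda$ and $\Omega$ simply connected.
* **No-slip walls, ill-prepared data.** Desjardins–Grenier–Lions–Masmoudi [DGLM] discovered the boundary damping of sound for isentropic *weak* solutions; see also [JM]. For strong solutions, Masmoudi–Sun–Wang–Zhang [MSWZ] treated isentropic flow in a flat strip, with a vertical viscosity that vanishes like a power of $\varepsilon$. They point out that the problem with fixed viscosity "has not been addressed", even for isentropic flow.

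### New results

**Theorem 1 (uniform existence).** For every $M\ge1$ there are $\varepsilon_0,T_0,C>0$ with the following property. Let $0<\varepsilon\le\varepsilon_0$ and $\rho_0=(1+\varepsilon q_0)/\theta_0$. Suppose that $\theta_0\ge1/M$, that $u_0=0$ and $\partial_n\theta_0=0$ on $\partial\Omega$, and that
$$
\|(u_0,q_0)\|_{H^1}+\varepsilon\|u_0\|_{H^2}+\varepsilon\|q_0\|_{W^{1,6}}+\|\theta_0\|_{W^{2,6}}\le M. \tag{1.3}
$$
Then the strong solution of (1.1) exists on $[0,T_0]$, satisfies $C^{-1}\le\rho,\theta\le C$, and obeys
$$
\begin{aligned}
\sup_{t\le T_0}\Big(&\|(u,\operatorname{div}u,\varepsilon\dot u,\dot\theta)\|_{L^2}+\|q\|_{H^1}+\|(\theta,\varepsilon u)\|_{H^2}+\|\rho\|_{W^{1,6}}\Big)\\
&+\|(u,\varepsilon\dot u,\dot\theta)\|_{L^2(0,T_0;H^1)}+\|u\|_{L^6((0,T_0)\times\Omega)}\le C .
\end{aligned}
$$

A *no-slip mode* of a positive function $\theta$ is a nonzero solution of
$$
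-\operatorname{div}(\theta\nabla\phi)=\Lambda\phi\quad\text{in }\Omega,\qquad \partial_n\phi=0\quad\text{on }\partial\Omega,\qquad \Lambda>0,
$$
whose trace on $\partial\Omega$ is locally constant. For constant $\theta$ and connected $\partial\Omega$, the absence of such modes is the geometric hypothesis of [DGLM].

Let $\mathbf H\subset L^2$ and $\mathbf V\subset H^1_0$ be the closures of the solenoidal fields in $C_c^\infty(\Omega)$. Let $\mathbb P$ be the orthogonal projection onto $\mathbf H$.

**Theorem 2 (convergence).** Let $\varepsilon\to0$ along a sequence, with data as in Theorem 1 that converge in $L^2$ to $(u^{\rm in},q^{\rm in},\theta^{\rm in})$. Assume one of the following:

* **(a)** $\theta^{\rm in}$ has no no-slip mode;
* **(b)** $q^{\rm in}$ is constant and $c_p\operatorname{div}u^{\rm in}=\kappa\Delta\theta^{\rm in}$.

Let $\bar q$ be the mean of $q^{\rm in}$. Then, along a subsequence,
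$$
\theta\to\bar\theta\ \text{ in } C([0,T_0]\times\bar\Omega)\cap L^2(0,T_0;H^2),\qquad (u,q)\to(\bar u,\bar q)\ \text{ in }L^2((0,T_0)\times\Omega).
$$
The limit solves (1.2), the momentum equation holding in distributions. Its initial data are $\bar\theta(0)=\theta^{\rm in}$ and $\mathbb P(\bar\rho\bar u)(0)=\mathbb P(u^{\rm in}/\theta^{\rm in})$. Moreover, if $\tau_\varepsilon\to0$ and $\tau_\varepsilon/\sqrt\varepsilon\to\infty$, then
$$
\|u-\bar u\|_{L^2(\tau_\varepsilon,T;H^1)}\to0\qquad\text{for every }T<T_0. \tag{1.4}
$$

**Proposition 3 (genericity).** For every $\Omega$, condition (a) holds on a dense $G_\delta$ subset of $\mathcal T=\{\theta\in W^{2,6}:\min\theta>0,\ \partial_n\theta=0\}$.

**Theorem 4 (isentropic flow).** Theorems 1 and 2 also hold for the mass and momentum equations with $p=\rho^\gamma=1+\varepsilon q$, $\gamma\ge1$, and $u|_{\partial\Omega}=0$. In their statements, set all temperatures equal to $1$ and take $\rho_0=(1+\varepsilon q_0)^{1/\gamma}$. The limit is then the incompressible Navier–Stokes system.

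The uniform existence statements need no condition on the shape of $\Omega$, on $\kappa$, or on the size of the data. To our knowledge, Theorem 2(a) is the first derivation of (1.2) from ill-prepared data in a three-dimensional bounded domain, for any boundary condition. Case (b) includes the data of [GJJO], without their restriction on $\kappa$, although our bounds are in weaker norms. We do not prove uniqueness for (1.2), and we do not identify the limiting momentum equation when both (a) and (b) fail.

### Method

The idea of [GJJO] is to subtract a gradient from the velocity and to remove the resulting tangential trace by a divergence-free Stokes lifting. The singular pressure does not act on this lifting. We use the idea twice.

For the thermal gradient $\frac\kappa{c_p}\nabla\theta$, it gives the energy identity on which both Theorems 1 and 2 rest. For the acoustic gradient, the lifting contains the oscillating boundary layer, and the trace has no uniform time regularity. We therefore use the lifting in transposed form, as for very weak solutions [FGS]. This bounds $u$ in the Serrin class $L^6_{t,x}$, which replaces the Lipschitz bound. We close the estimates with Hoff's material derivative method [Ho] and a relaxation lemma for the pressure.

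## 2. Tools

We write $\|\cdot\|_r$ for the norm of $L^r(\Omega)$ and $\|\cdot\|_{a,r}$ for the norm of $L^a(0,T;L^r)$, always with $T\le1$. The space $W_r^{2,1}$ is $L^r(0,T;W^{2,r})\cap W^{1,r}(0,T;L^r)$. We use the following known results.

**Local existence** ([CK]; see [HL] for these boundary conditions and [CCK] for isentropic flow). Fix $\varepsilon$. Let $\rho_0\in W^{1,6}$ and $u_0,\theta_0\in H^2$ satisfy the boundary conditions, with $\inf\rho_0>0$ and $\inf\theta_0>0$. Then there is a unique local *strong solution*, meaning
$$
\rho\in C_tW^{1,6},\qquad (u,\theta)\in C_tH^2\cap L^2_tW^{2,6},\qquad (u_t,\theta_t)\in L^\infty_tL^2\cap L^2_tH^1 .
$$
It continues as long as $\|\rho\|_{W^{1,6}}+\|(u,\theta)\|_{H^2}+\|(\rho^{-1},\theta^{-1})\|_\infty$ stays bounded.

**Elliptic estimates.** We use $W^{2,r}$ regularity for the Neumann Laplacian and for the Dirichlet problem for strongly elliptic systems [ADN]. We also use the $W^{1,r}$ and $W^{2,r}$ theory of the stationary Stokes system with prescribed divergence [Ga, Ch. IV].

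**Maximal regularity** ([Da, §3], [DHP]). Let $\rho_*(x)$ be Lipschitz and bounded below by a positive constant, and let $1<r<\infty$. The problems
$$
\begin{aligned}
&\rho_*\psi_t-\mu\Delta\psi+\nabla\pi=f,\quad \operatorname{div}\psi=0,\quad \psi|_{\partial\Omega}=0,\quad\psi(0)=0,\\
&c_p\rho_*\varphi_t-\kappa\Delta\varphi=f,\quad \partial_n\varphi|_{\partial\Omega}=0,\quad\varphi(0)=0
\end{aligned}
$$
are uniquely solvable, with $\|(\psi,\varphi)\|_{W_r^{2,1}}+\|\nabla\pi\|_{r,r}\le C\|f\|_{r,r}$. The constant is independent of $T\le1$. It depends on $\rho_*$ only through its Lipschitz norm and its lower bound.

**Embeddings.** By [LSU, Lemma II.3.3], $\varphi\in W^{2,1}_{6/5}$ implies $\varphi\in L^{30/13}_{t,x}$ and $\nabla\varphi\in L^{30/19}_{t,x}$, while $\varphi\in W_6^{2,1}$ has bounded gradient. Hence, if $\varphi$ vanishes at $t=0$ or at $t=T$,
$$
\begin{gathered}
T^{-1/6}\|\varphi\|_{\infty,6/5}+\|\varphi\|_{2,2}+T^{-1/30}\|\nabla\varphi\|_{3/2,3/2}\le C\|\varphi\|_{W^{2,1}_{6/5}},\\
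\|\nabla\varphi\|_{\infty,\infty}\le C\|\varphi\|_{W^{2,1}_6},
\end{gathered}\tag{2.1}
$$
with $C$ independent of $T$. We also use the Gagliardo–Nirenberg inequalities
$$
\begin{gathered}
\|f\|_3^2\lesssim\|f\|_2\|f\|_{H^1},\qquad \|f\|_\infty^2\lesssim\|f\|_6\|f\|_{W^{1,6}},\qquad \|f\|_\infty\lesssim\|f\|_2^{1/4}\|f\|_{H^2}^{3/4},\\
\|\nabla f\|_3^2\lesssim\|f\|_6\|f\|_{H^2},\qquad \|\nabla f\|_4^2\lesssim\|f\|_6\|f\|_{W^{2,3}},\qquad \|\nabla f\|_4^2\lesssim\|f\|_2^{1/4}\|f\|_{H^2}^{7/4}.
\end{gathered}
$$

### The Stokes lifting

For $g$ of mean zero, let $\mathcal Bg=W$ solve $-\Delta W+\nabla\pi=0$, $\operatorname{div}W=g$, $W|_{\partial\Omega}=0$. Then $\|\mathcal Bg\|_{W^{1,r}}\le C\|g\|_r$.

**Lemma 2.1.** If $\theta\in H^2$ and $\partial_n\theta=0$, then $\|\mathcal B\Delta\theta\|_2\le C\|\nabla\theta\|_2$.

*Proof.* Given $f\in L^2$, solve $-\Delta\psi+\nabla\varphi=f$ with $\psi\in\mathbf V\cap H^2$. For $W=\mathcal B\Delta\theta$ we have $\int\nabla W:\nabla\psi=0$. Therefore
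$$
\int W\cdot f=-\int\varphi\Delta\theta=\int\nabla\varphi\cdot\nabla\theta\le C\|f\|_2\|\nabla\theta\|_2 .\qquad\square
$$

### A relaxation lemma

Let $L^{-1}$ be the inverse of $L$ with Dirichlet conditions, and put $K=\operatorname{div}L^{-1}\nabla$. This operator is bounded on $W^{1,r}$.

**Lemma 2.2.** There are $\delta_0,c,C>0$ such that the following holds for $r\in\{2,3,6\}$. Let $u\in L^1(0,T;W^{1,\infty})$ vanish on $\partial\Omega$, and suppose that $\int_I\|\nabla u\|_\infty\le\delta_0$ on every interval $I$ of length at most $\varepsilon^2$. For $f(0)\in W^{1,r}$ and $g\in L^1_tW^{1,r}$, the equation $\varepsilon^2\dot f+Kf=g$ has a unique solution in $C_tW^{1,r}$, and
$$
\|\nabla f(t)\|_r\le Ce^{-ct/\varepsilon^2}\|\nabla f(0)\|_r+C\int_0^t\varepsilon^{-2}e^{-c(t-t')/\varepsilon^2}\|\nabla g(t')\|_r\,dt' .
$$

*Proof.* We first show that $e^{-tK}$ decays exponentially on $X=W^{1,r}/\{\text{constants}\}$. Let $\operatorname{Re}\xi\ge0$. For mean-zero representatives, $(K+\xi)f=g$ means
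$$
Lv=\nabla f,\qquad \operatorname{div}v+\xi f=g,\qquad v|_{\partial\Omega}=0 .
$$
For $\xi=0$ this is a Stokes system with pressure $f-(\mu+\lambda)g$. For $\xi\ne0$ it reduces to
$$
\mu\Delta v+(\mu+\lambda+\xi^{-1})\nabla\operatorname{div}v=\xi^{-1}\nabla g ,
$$
which is coercive and strongly elliptic because $\operatorname{Re}\xi^{-1}\ge0$. In both cases there is a unique solution $v\in W^{2,r}$. Thus the compact spectrum of $K$ lies in the open right half-plane, and $\|e^{-tK}\|_{X\to X}\le Ce^{-\alpha t}$ for some $\alpha>0$.

Existence and uniqueness hold because $K$ is a bounded perturbation of a transport equation. By rescaling time and using Duhamel's formula, it suffices to treat $\varepsilon=1$ and $g=0$. Put $a(t)=\|\nabla u(t)\|_\infty$, $\nu=2\mu+\lambda$ and $R=K-\nu^{-1}$. Taking the divergence of $Lv=\nabla f$ shows that $Rf$ is harmonic for every $f$.

Define $h$ by $h_t+\nu^{-1}h=-Rf$ and $h(0)=0$, and put $k=f-h$. Then $h$ is harmonic, and
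$$
h_t+Kh=-Rk,\qquad \dot k+\nu^{-1}k=-u\cdot\nabla h .
$$
Let $z=\operatorname{dist}(\cdot,\partial\Omega)$. Interior estimates for harmonic functions give $\|z\nabla^2h\|_r\le C\|\nabla h\|_r$. Since $|u|\le az$, it follows that $\|\nabla(u\cdot\nabla h)\|_r\le Ca\|\nabla h\|_r$. Hence $x=\|\nabla k\|_r$ and $y=\|\nabla h\|_r$ satisfy
$$
x(t)\le e^{-t/\nu}x(0)+C\int_0^te^{-(t-t')/\nu}a\,(x+y)\,dt',\qquad y(t)\le C\int_0^te^{-\alpha(t-t')}x\,dt' .
$$
Take $2c=\min(\alpha,\nu^{-1})$ and $A=\sup_te^{ct}x(t)$. The second inequality gives $y\le CAe^{-ct}$. The first then gives $A\le x(0)+C\delta_0A$. Choose $\delta_0$ so that $C\delta_0\le\frac12$. $\square$

## 3. Proof of Theorem 1

Put
$$
w=\varepsilon u,\qquad d=\operatorname{div}u,\qquad \Phi=\mathbb S(w):\nabla w,\qquad \rho_*=1/\theta_0 .
$$
The equations give
$$
Lw=\rho\dot w+\nabla q,\qquad \kappa\Delta\theta=c_v\rho\dot\theta+pd-\Phi, \tag{3.1}
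$$
$$
\dot p=\rho\dot\theta-pd,\qquad c_p\rho\dot\theta-\kappa\Delta\theta=\varepsilon\dot q+\Phi. \tag{3.2}
$$
Define $\mathcal N(T)=\mathcal N_0+\mathcal N_1+\mathcal N_2$, where
$$
\begin{aligned}
\mathcal N_0&=\|(u,q)\|_{\infty,2}+\|\nabla u\|_{2,2}+\|u\|_{6,6},\\
\mathcal N_1&=\|(\dot w,d,\dot\theta)\|_{\infty,2}+\|(\nabla\dot w,\nabla\dot\theta)\|_{2,2},\\
\mathcal N_2&=\|\nabla q\|_{\infty,2}+\|\nabla q\|_{4,3}+\|\nabla\rho\|_{\infty,6}.
\end{aligned}
$$
Assume that on $[0,T]$
$$
\mathcal N(T)\le N,\qquad \tfrac12\le p\le2,\qquad \tfrac12\theta_0\le\theta\le2\theta_0. \tag{B}
$$

**Conventions.** Constants $C$ depend only on $M$, $\Omega$ and the physical parameters. Constants $C_N$ may also depend on $N$. The symbol $\delta$ denotes any quantity bounded by $C_N(T^a+\varepsilon^a)$ with an absolute exponent $a>0$. We take $T$ and $\varepsilon$ small, depending on $N$, whenever one of these finitely many quantities must be small.

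The goal is to prove $\mathcal N\le C+\delta$.

### Step 1. Consequences of (B)

Interpolation, elliptic regularity in (3.1), and $\|w\|_{\infty,2}\le N\varepsilon$ give
$$
\begin{gathered}
\|(\dot w,\dot\theta)\|_{4,3}+\|w\|_{L^\infty H^2}+\|w\|_{L^4W^{2,3}}+\|\Phi\|_{\infty,3}\le C_N,\\
\|\Phi\|_{\infty,2}+\|w\|_{\infty,\infty}\le C_N\varepsilon^{1/4},
\end{gathered}\tag{3.3}
$$
and then
$$
\|\theta\|_{L^\infty H^2}\le C(1+\mathcal N_1)+\delta. \tag{3.4}
$$
Thus $\|\nabla p\|_{\infty,6}\le C_N$, while $\|p-1\|_{\infty,6}\le C_N\varepsilon$. Also $\|\theta_t\|_{4,3}\le C_N$, because $\theta_t=\dot\theta-u\cdot\nabla\theta$. Interpolation yields
$$
\|p-1\|_{\infty,\infty}\le C_N\varepsilon^{1/2},\qquad \|(\theta-\theta_0,\rho-\rho_*)\|_{\infty,\infty}\le\delta. \tag{3.5}
$$

The $L^2(\Omega)$ norms of $\varepsilon|\nabla u|^2$, $|u||\nabla^2w|$ and $|u||\nabla q|$ are at most $C\|u\|_6(\|w\|_{W^{2,3}}+\|\nabla q\|_3)$. This function is bounded by $C_N$ in $L^{12/5}(0,T)$. Consequently
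$$
\big\|\varepsilon|\nabla u|^2+|u||\nabla^2w|+|u||\nabla q|\big\|_{2,2}\le\delta,\qquad \|(\nabla w_t,\varepsilon\dot d)\|_{2,2}\le C_N. \tag{3.6}
$$
The second bound uses $w_t=\dot w-u\cdot\nabla w$ and $\varepsilon\dot d=\operatorname{div}\dot w-\varepsilon\,\partial_iu^j\partial_ju^i$.

Next, $\|u\|_{\infty,6}^4\le\|u_0\|_6^4+4\|u\|_{6,6}^3\|u_t\|_{2,6}\le C_N/\varepsilon$. Since $\|\nabla w\|_3\le C_N(\varepsilon\|u\|_6)^{1/2}$, we obtain
$$
\big\||u||\nabla w|\big\|_{\infty,2}\le C_N\varepsilon^{1/8}. \tag{3.7}
$$

Finally, (3.1) gives $\|w\|_{W^{2,6}}\le C_N(\|\nabla\dot w\|_2+\varepsilon^{-1})$. Therefore $\|\nabla u\|_\infty\le C_N\varepsilon^{-1}(\|\nabla\dot w\|_2+\varepsilon^{-1})^{1/2}$, and
$$
\int_I\|\nabla u\|_\infty\le C_N\varepsilon^{1/2}\qquad\text{whenever }|I|\le\varepsilon^2 .
$$
So Lemma 2.2 applies.

### Step 2. The Serrin norm

Let $\|f\|_{6/5,6/5}=1$. Solve the backward Stokes problem
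$$
-\rho_*\psi_t-\mu\Delta\psi+\nabla\pi=f,\qquad \operatorname{div}\psi=0,\qquad \psi|_{\partial\Omega}=0,\qquad \psi(T)=0,
$$
with $\int\pi=0$. Then $\|\psi\|_{W^{2,1}_{6/5}}+\|\pi\|_{6/5,2}\le C$, because $W^{1,6/5}\subset L^2$.

Test the momentum equation with $\psi$. The singular pressure drops out, and we find
$$
\iint u\cdot f=\int\rho_0u_0\cdot\psi(0)+\iint(\rho-\rho_*)u\cdot\psi_t+\iint\rho u\otimes u:\nabla\psi-\iint\pi d .
$$
By (2.1) and (3.5), the four terms are at most $CT^{1/6}$, $\delta$, $CT^{1/30}N^2$ and $CT^{1/6}N$. Hence
$$
\|u\|_{6,6}\le\delta. \tag{3.8}
$$

### Step 3. The divergence

Let $\sigma=\log p$. Then $d=\dot\theta/\theta-\dot\sigma$ and $|\sigma|\le2\varepsilon|q|$. Since $\frac{\rm d}{{\rm d}t}\int\rho f=\int\rho\dot f$,
$$
\int\rho|d|^3=\int\rho|d|d\,\frac{\dot\theta}\theta-\frac{\rm d}{{\rm d}t}\int\rho\sigma|d|d+2\int\rho\sigma|d|\dot d .
$$
Integrating in time gives
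$$
\|d\|_{3,3}^3\le C\Big(\|\dot\theta\|_{3,3}\|d\|_{3,3}^2+\|p-1\|_{\infty,\infty}N^2+\|q\|_{6,6}\|d\|_{3,3}\|\varepsilon\dot d\|_{2,2}\Big).
$$
Here $\|\dot\theta\|_{3,3}\le C_NT^{1/12}$ and $\|q\|_{6,6}\le C_NT^{1/6}$. Using (3.5), (3.6) and then (3.1), we conclude that
$$
\|(d,\dot\theta)\|_{3,3}+\|\theta\|_{L^3W^{2,3}}\le\delta. \tag{3.9}
$$

### Step 4. Splitting the temperature

Let $r\in\{6/5,6\}$, and let $\varphi$ vanish at $t=0$ or at $t=T$. By (2.1), (3.5) and (3.8),
$$
\|(\rho-\rho_*)\varphi_t\|_{r,r}+\|\rho u\cdot\nabla\varphi\|_{r,r}\le\delta\|\varphi\|_{W^{2,1}_r}.
$$
By perturbation, maximal regularity in $L^r$ therefore holds for the forward and backward Neumann problems $\pm c_p\rho\dot\varphi-\kappa\Delta\varphi=f$. It also bounds $\|\dot\varphi\|_{r,r}$.

Let $\Theta$ solve $c_p\rho\dot\Theta=\kappa\Delta\Theta$ with $\partial_n\Theta=0$ and $\Theta(0)=\theta_0$. The case $r=6$, applied to $\Theta-\theta_0$, gives
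$$
\|\Theta\|_{W^{2,1}_6}+\|\nabla\Theta\|_{\infty,\infty}\le C. \tag{3.10}
$$

Put $\zeta=\theta-\Theta$. For smooth $f$, solve $-c_p\rho\dot\varphi-\kappa\Delta\varphi=f$ with $\partial_n\varphi=0$ and $\varphi(T)=0$. By (3.2),
$$
\iint\zeta f=\iint(\varepsilon\dot q+\Phi)\varphi=-\varepsilon\int q_0\varphi(0)-\varepsilon\iint q(\dot\varphi+d\varphi)+\iint\Phi\varphi .
$$
We have $\|qd\|_{2,2}\le C_N$ by (3.9), and $\|\Phi\|_{2,2}\le C_N\varepsilon$ by (3.6). So the right side is at most $C_N\varepsilon\|f\|_{6/5,6/5}$. It follows that
$$
\|\zeta\|_{6,6}\le C_N\varepsilon,\qquad \|\nabla\zeta\|_{4,4}^2\le C\|\zeta\|_{6,6}\|\zeta\|_{L^3W^{2,3}}\le C_N\varepsilon. \tag{3.11}
$$
By (3.6), $\|\nabla u\|_{4,4}^2\le\delta/\varepsilon$. The powers of $\varepsilon$ cancel, and we obtain
$$
\big\||\nabla u||\nabla\theta|\big\|_{2,2}\le C\|\nabla u\|_{2,2}+\delta. \tag{3.12}
$$
Together with (3.8) and (3.9), this also gives $\|\nabla\theta_t\|_{2,2}\le C_N$.

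### Step 5. The energy estimate

Define
$$
U=\frac\kappa{c_p}\mathcal B\Delta\theta,\qquad \ell=U-\frac\kappa{c_p}\nabla\theta,\qquad Z=u-U=\Big(u-\frac\kappa{c_p}\nabla\theta\Big)-\ell .
$$
The field $\ell\in\mathbf H$ is the stationary Stokes lifting of the tangential trace of $u-\frac\kappa{c_p}\nabla\theta$. Thus $Z$ is the analogue of the test function in [GJJO]. Lemma 2.1, applied to time differences, and the bounds above give
$$
\|U\|_{L^\infty H^1}+\|U\|_{L^3W^{1,3}}+\|(U_t,\dot U,\ell_t)\|_{2,2}\le C_N. \tag{3.13}
$$
The equations for $Z$ and $q$ are
$$
\rho\dot Z+\varepsilon^{-1}\nabla q=Lu-\rho\dot U,\qquad \varepsilon\dot q+\gamma\operatorname{div}Z=-\gamma\varepsilon qd+\Phi/c_v. \tag{3.14}
$$
Test them with $Z$ and $q/(\gamma\varepsilon)$. The singular terms cancel because $Z|_{\partial\Omega}=0$. With
$$
E=\int\Big(\frac12\rho|Z|^2+\frac{q^2}{2\gamma}\Big),\qquad \beta=1-\frac1{2\gamma},
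$$
we obtain
$$
E'+\int\mathbb S(u):\nabla Z=-\int\rho\dot U\cdot Z-\beta\int q^2d+\frac1{c_p\varepsilon}\int q\Phi. \tag{3.15}
$$
The $L^1(0,T)$ norm of the last term is at most $C\|p-1\|_{\infty,\infty}\|\nabla u\|_{2,2}^2\le C_N\varepsilon^{1/2}$. The other two terms on the right, and $\int\mathbb S(u):\nabla U$, have $L^1(0,T)$ norm at most $C_NT^{1/2}$.

Moreover $\int\mathbb S(u):\nabla u\ge\mu\|\nabla u\|_2^2$, $E(0)\le C$, and $\|U\|_{\infty,2}\le C+C_NT^{1/2}$. With (3.8), this proves
$$
\mathcal N_0\le C+\delta. \tag{3.16}
$$

### Step 6. Material derivatives

The operator $\mathcal Df=f_t+\operatorname{div}(fu)$ satisfies
$$
\mathcal D(\rho f)=\rho\dot f,\qquad \mathcal D\operatorname{div}G=\operatorname{div}(\dot G+dG-G\cdot\nabla u).
$$
If $G\cdot n=0$ on $\partial\Omega$, the second identity can be tested with any $H^1$ function without a boundary term. Indeed, the flux on its right side equals $G_t+u\operatorname{div}G+\operatorname{curl}(G\times u)$, and $u$ vanishes on $\partial\Omega$.

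Apply $\mathcal D$ to the two equations (3.1), and test with $\dot w\in L^2H^1_0$ and $\dot\theta/\theta\in L^2H^1$. For fixed $\varepsilon$, the differentiated equations hold in $L^2H^{-1}$ and $L^2(H^1)'$. The Lions–Magenes chain rule therefore justifies the calculation.

**Momentum.** Introduce the symmetric bilinear form
$$
J(a,b)=\operatorname{div}a\operatorname{div}b-\partial_ia^j\partial_jb^i=\operatorname{div}(a\operatorname{div}b-a\cdot\nabla b).
$$
Since $u|_{\partial\Omega}=0$,
$$
\Big|\int qJ(u,b)\Big|\le C\int|u||\nabla q||\nabla b|. \tag{3.17}
$$
The momentum equation gives
$$
\frac12\frac{\rm d}{{\rm d}t}\int\rho|\dot w|^2+\int\mathbb S(\dot w):\nabla\dot w=\int\dot p\operatorname{div}\dot u+\int qJ(u,\dot w)+O\Big(\int\varepsilon|\nabla u|^2|\nabla\dot w|\Big).
$$
By (3.6) and (3.17), the last two terms contribute $\delta$ after integration in time.

In the first term, use $\operatorname{div}\dot u=\dot d+d^2-J(u,u)$. The term $\int\dot p\,d^2$ contributes $\delta$, by (3.2) and (3.9). Next,
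$$
\int\dot p\,J(u,u)=\frac{\rm d}{{\rm d}t}\int qJ(u,w)-2\int qJ(u,w_t)+\varepsilon\int(u\cdot\nabla q)J(u,u).
$$
Its integral over any $[0,t]\subset[0,T]$ is bounded by $\delta$, by (3.6), (3.7) and (3.17). The remaining term is
$$
\int\dot p\,\dot d=\int\rho\dot\theta\dot d-\frac12\frac{\rm d}{{\rm d}t}\int pd^2+\frac12\int\rho\dot\theta d^2, \tag{3.18}
$$
and its last summand again contributes $\delta$.

**Temperature.** The differentiated equation is
$$
\rho(c_v\ddot\theta+\dot\theta d+\theta\dot d)=\kappa\operatorname{div}\big(\nabla\dot\theta+d\nabla\theta-(\nabla u+\nabla u^{\mathsf T})\nabla\theta\big)+\dot\Phi+d\Phi .
$$
Testing with $\dot\theta/\theta$ gives
$$
\frac{c_v}2\frac{\rm d}{{\rm d}t}\int\frac{\rho\dot\theta^2}\theta+\kappa\int\frac{|\nabla\dot\theta|^2}\theta+\int\rho\dot\theta\dot d\le C\int|\nabla u||\nabla\theta||\nabla\dot\theta|+C\int\mathcal R,
$$
where
$$
\mathcal R=|\dot\theta|^3+|d|^3+|\dot\theta||\nabla\theta|\big(|\nabla\dot\theta|+|\nabla u||\nabla\theta|\big)+|\dot\theta||\nabla w|\big(|\nabla\dot w|+\varepsilon|\nabla u|^2\big).
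$$
We have $\||\dot\theta|(|\nabla\theta|+|\nabla w|)\|_{2,2}\le C_N\|\dot\theta\|_{2,3}\le\delta$. By (3.6), (3.9) and (3.12), it follows that $\iint\mathcal R\le\delta$.

**Sum.** When the two relations are added, the terms $\int\rho\dot\theta\dot d$ cancel. By (1.3) and (3.1), $\|(\dot w,d,\dot\theta)(0)\|_2\le C$. Young's inequality, (3.12) and (3.16) now give
$$
\mathcal N_1\le C+C\big\||\nabla u||\nabla\theta|\big\|_{2,2}+\delta\le C+\delta. \tag{3.19}
$$

### Step 7. The pressure gradient

Put $s=\varepsilon^{-1}\log p$ and $\vartheta=\log\theta$, so that $\nabla q=p\nabla s$. Equations (3.1) and (3.2) give
$$
\varepsilon^2\dot s+Ks=g+\varepsilon\dot\vartheta,\qquad g=-\operatorname{div}L^{-1}\big(\rho\dot w+(p-1)\nabla s\big). \tag{3.20}
$$
By (3.5), $\|\nabla g\|_r\le C\|\dot w\|_r+C_N\varepsilon^{1/2}\|\nabla q\|_r$. Hence (3.4) and (3.19) imply
$$
\begin{gathered}
\|\nabla g\|_{\infty,2}+\|\nabla g\|_{4,3}+\|\nabla\dot\vartheta\|_{2,2}+\|\nabla\vartheta\|_{\infty,6}\le C+\delta,\\
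\varepsilon\|\nabla g(t)\|_6\le C\varepsilon\|\nabla\dot w(t)\|_2+\delta .
\end{gathered}
$$
The kernel in Lemma 2.2 has $L^1$ norm $O(1)$ and $L^2$ norm $O(1/\varepsilon)$. We apply the lemma in three ways.

First, with $r=2$, it gives $\|\nabla s\|_{\infty,2}\le C+\delta$.

Second, $\eta=\log\rho=\varepsilon s-\vartheta$ solves $\varepsilon^2\dot\eta+K\eta=\varepsilon g-K\vartheta$. With $r=6$ we get
$$
\|\nabla\rho\|_{\infty,6}+\varepsilon\|\nabla s\|_{\infty,6}\le C+\delta .
$$

Third, write $s=s_1+s_2$, where $\varepsilon^2\dot s_1+Ks_1=g$ and $s_1(0)=0$. With $r=3$ and $r=6$ we get
$$
\|\nabla s_1\|_{4,3}+\varepsilon\|\nabla s_1\|_{\infty,6}\le C+\delta .
$$
In particular $\varepsilon\|\nabla s_2\|_{\infty,6}\le C+\delta$. The function $s_2$ has source $\varepsilon\dot\vartheta$ and initial value $s(0)$, so the case $r=2$ gives $\|\nabla s_2\|_{2,2}\le\varepsilon(C+\delta)$. Therefore
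$$
\|\nabla s_2\|_{4,3}^2\le\|\nabla s_2\|_{2,2}\|\nabla s_2\|_{\infty,6}\le C+\delta .
$$
We have proved $\mathcal N_2\le C+\delta$.

### Step 8. Conclusion

Under (B) we have shown that $\mathcal N(T)\le C_*+\delta$, with $C_*$ independent of $N$. Enlarge $C_*$ so that also $\mathcal N(0+)\le C_*$, and take $N=C_*+2$. Choose $T_0$ and $\varepsilon_0$ so small that this bound and (3.5) strictly improve every inequality in (B) for $T\le T_0$ and $\varepsilon\le\varepsilon_0$.

The function $\mathcal N$ is continuous, and (1.3) gives $\|p(0)-1\|_\infty\le C\varepsilon^{1/2}$. Hence (B) holds initially and persists up to $T_0$, as long as the solution exists. For fixed $\varepsilon$, the bounds (B), (3.3) and (3.4) control the continuation norm. Theorem 1 follows. $\square$

## 4. Proof of Theorem 2

All bounds of Section 3 now hold uniformly on $[0,T_0]$.

### 4.1. Compactness

The temperature is bounded in $L^\infty H^2\cap H^1_tH^1$. Along a subsequence,
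$$
\theta\to\bar\theta\ \text{ in }C_tW^{1,4},\qquad \rho\to\bar\rho=1/\bar\theta\ \text{ uniformly},\qquad u\rightharpoonup\bar u\ \text{ in }L^2H^1_0\cap L^6_{t,x}.
$$
By (3.10) and (3.11), $\nabla\bar\theta$ is bounded. By (3.9), $\rho_t=-\operatorname{div}(\rho u)$ converges weakly to $\bar\rho_t$ in $L^3_{t,x}$. From (3.3), (3.5) and (3.14),
$$
\dot p+\gamma\operatorname{div}Z\to0\quad\text{and}\quad \varepsilon q_t+\gamma\operatorname{div}Z\to0\qquad\text{in }L^\infty L^2. \tag{4.1}
$$
Passing to the limit in (4.1) and (3.2) gives the first line of (1.2). The total energy $\int(c_vp+\frac12\rho|w|^2)$ is conserved, so
$$
\int q(t)\to|\Omega|\bar q\qquad\text{uniformly in }t. \tag{4.2}
$$

**Lemma 4.1.** $\theta\to\bar\theta$ in $L^2H^2$.

*Proof.* In $L^2_{t,x}$ we have $\kappa\Delta\theta=c_v\rho\dot\theta+d+o(1)$ and $d=\rho\dot\theta-\varepsilon q_t+o(1)$. The function $\rho\dot\theta$ is bounded in $L^2H^1$.

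Fix $h\in(0,1)$. Let $\langle f\rangle(t)$ be the average of $f$ over $[t,t+h\varepsilon]$, set equal to zero if $t+h\varepsilon>T_0$. Since $\varepsilon d_t$ is bounded in $L^2_{t,x}$ and $d$ in $L^\infty L^2$, we have $\|d-\langle d\rangle\|_{2,2}\le Ch+o(1)$. Also $\langle\varepsilon q_t\rangle=h^{-1}(q(t+h\varepsilon)-q(t))$ has norm at most $C/h$ in $L^2H^1$.

Thus $\Delta\theta=a+b$, with $\|a\|_{L^2H^1}\le C/h$ and $\|b\|_{2,2}\le Ch+o(1)$. By weak convergence and the Neumann condition,
$$
\|\Delta(\theta-\bar\theta)\|_{2,2}^2=-\iint\nabla(\theta-\bar\theta)\cdot\nabla a+\iint b\,\Delta(\theta-\bar\theta)+o(1)\le Ch+o(1).
$$
Let $\varepsilon\to0$ and then $h\to0$. $\square$

Put $\bar U=\frac\kappa{c_p}\mathcal B\Delta\bar\theta$, $\bar Z=\bar u-\bar U\in L^2\mathbf V$, and $Y=Z-\bar Z$. By Lemma 4.1 and (3.13),
$$
u=\bar u+Y+(U-\bar U),\qquad U\to\bar U\ \text{ in }L^6H^1,\qquad Y\rightharpoonup0\ \text{ in }L^2H^1_0\cap L^6_{t,x}. \tag{4.3}
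$$

Let $m=\mathbb P(\rho Z)$. By (3.14), $m_t=F$ in $\mathbf V'$, where
$$
F=-\operatorname{div}(\rho u\otimes Z)+Lu-\rho\dot U .
$$
The sequence $F$ is bounded in $L^2H^{-1}$, so we may assume that $F\rightharpoonup\bar F$. The sequence $m$ is bounded in $L^2H^1\cap L^\infty L^2$. By the Aubin–Lions lemma,
$$
m\to\bar m=\mathbb P(\bar\rho\bar Z)\ \text{ in }L^2\mathbf H\cap C_t\mathbf V',\qquad \mathbb P(\rho Y)\to0\ \text{ in }L^2\mathbf H. \tag{4.4}
$$
The operator $\mathbb P\bar\rho(t)$ is invertible on $\mathbf H$ and norm continuous in $t$. Hence $\bar Z$ is weakly continuous in $\mathbf H$.

Let the superscript $+$ denote a time shift by $h$. Then
$$
(\bar m^+-\bar m,\bar Z^++\bar Z)=\int\bar\rho^+|\bar Z^+|^2-\int\bar\rho|\bar Z|^2+\int(\bar\rho^+-\bar\rho)\,\bar Z^+\cdot\bar Z .
$$
Divide by $h$ and let $h\to0$. This shows that $\frac12\int\bar\rho|\bar Z|^2$ agrees almost everywhere with an absolutely continuous function $e$, and that
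$$
e'=\langle\bar F,\bar Z\rangle-\frac12\int\bar\rho_t|\bar Z|^2,\qquad e(0)\ge\frac12\int\bar\rho(0)|\bar Z(0)|^2. \tag{4.5}
$$
The inequality follows from weak lower semicontinuity.

### 4.2. The initial acoustic energy disappears

**Lemma 4.2.** For every $A\in C^\infty(\bar\Omega;\mathbb R^3)$ and almost every $t$,
$$
\Big|\int_{\partial\Omega}q\;n\cdot\operatorname{curl}A\Big|\le C_A\,\varepsilon^{1/4}\big(1+\|\nabla u\|_2+\|\nabla\dot w\|_2\big).
$$

*Proof.* We may assume that $A$ is supported in a collar where $z=\operatorname{dist}(\cdot,\partial\Omega)$ is smooth. Put $\psi=\nabla z\times A$. Then $\psi\cdot\nabla z=0$, and $\operatorname{div}\psi=n\cdot\operatorname{curl}A$ on $\partial\Omega$.

Let $\chi_\varepsilon=\varepsilon^{-1/2}\chi(z/\sqrt\varepsilon)$, where $\chi\in C_c^\infty(0,1)$ has integral one. Testing the first equation in (3.1) with $\chi_\varepsilon\psi$ gives
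$$
\int q\chi_\varepsilon\operatorname{div}\psi=\varepsilon\int\mathbb S(u):\nabla(\chi_\varepsilon\psi)+\int\rho\dot w\cdot\chi_\varepsilon\psi .
$$
The left side differs from the boundary integral by $O(\varepsilon^{1/4}\|q\|_{H^1})$. On the right side use $\|\nabla(\chi_\varepsilon\psi)\|_2\le C\varepsilon^{-3/4}$, $\|z\chi_\varepsilon\|_2\le C\varepsilon^{1/4}$, and Hardy's inequality $\|\dot w/z\|_2\le C\|\nabla\dot w\|_2$. $\square$

**Lemma 4.3.** Let $\tau_\varepsilon$ be as in Theorem 2. There are times $t_\varepsilon\in[0,\tau_\varepsilon]$ such that
$$
\limsup_{\varepsilon\to0}E(t_\varepsilon)\le e(0)+\frac{|\Omega|\bar q^2}{2\gamma}.
$$

*Proof.* In case (b), take $t_\varepsilon=0$. Then $q(0)\to\bar q$, and $Z(0)$ converges strongly to an element of $\mathbf H$. By (4.4) this element is $\bar Z(0)$, and (4.5) concludes the proof.

Now assume (a).

*Choice of time.* Let $b=\|\nabla u\|_2^2+\|\nabla\dot w\|_2^2$, extended by zero beyond $T_0$, and put
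$$
G(t)=b(t)+\int_0^\infty e^{-\tau}b(t+\varepsilon\tau)\,d\tau .
$$
Since $\int G\le C$, there is $t_\varepsilon\in(\sqrt\varepsilon,\tau_\varepsilon)$ with
$$
\sqrt\varepsilon\,G(t_\varepsilon)\le t_\varepsilon G(t_\varepsilon)\le\frac{C}{\log(\tau_\varepsilon/\sqrt\varepsilon)}\to0. \tag{4.6}
$$

*The limiting wave.* Consider $(q,Z)(t_\varepsilon+\varepsilon\tau)$ for $\tau$ in bounded subsets of $[0,\infty)$. The $\tau$-derivatives are bounded in $L^2_\tau L^2$, by (4.1) and the identity
$$
\varepsilon Z_t=\rho^{-1}(Lw-\nabla q)-u\cdot\nabla w-\varepsilon U_t .
$$
In this identity $Lw$ tends weakly to zero, because $w$ is bounded in $H^2$ and tends to zero in $L^2$. The last two terms tend to zero in $L^2_\tau L^2$, by (3.7) and (3.13). Also $\rho^{-1}\to\theta^{\rm in}$ uniformly.

So every subsequence has a further subsequence converging to some $(\hat q,\hat Z)$ for every $\tau$, strongly in $L^2$ for $q$ and weakly for $Z$. The limit satisfies $\hat q\in L^\infty(0,\infty;H^1)$ and
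$$
\partial_\tau\hat Z=-\theta^{\rm in}\nabla\hat q,\qquad \partial_\tau\int\hat q\phi=\gamma\int\hat Z\cdot\nabla\phi\quad\text{for all }\phi\in H^1. \tag{4.7}
$$
By Lemma 4.2 and (4.6), $\int_{\partial\Omega}\hat q\,n\cdot\operatorname{curl}A=0$ for every $A$ and almost every $\tau$. This says that the tangential gradient of the trace vanishes. Thus $\hat q(\tau)$ belongs to the closed subspace $\mathcal X\subset H^1$ of functions with locally constant trace.

Let $\Lambda_j>0$ be the distinct positive Neumann eigenvalues of $-\operatorname{div}(\theta^{\rm in}\nabla\,\cdot\,)$, and let $\omega_j=\sqrt{\gamma\Lambda_j}$. By (4.7), the projection of $\hat q$ onto the $j$th eigenspace has the form $a_j\cos\omega_j\tau+b_j\sin\omega_j\tau$. As $S\to\infty$,
$$
\frac2S\int_0^S\hat q(\tau)\cos\omega_j\tau\,d\tau\rightharpoonup a_j\quad\text{in }H^1,
$$
because these averages are bounded in $H^1$ and each of their spectral projections converges. Hence $a_j\in\mathcal X$, and likewise $b_j\in\mathcal X$. By (a), all $a_j$ and $b_j$ vanish.

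By (4.2), $\hat q\equiv\bar q$. Then (4.7) gives $\hat Z(0)\in\mathbf H$, and (4.4) gives $\hat Z(0)=\bar Z(0)$. These limits do not depend on the further subsequence. Therefore, in $L^2$,
$$
q(t_\varepsilon)\to\bar q,\qquad Z(t_\varepsilon)\rightharpoonup\bar Z(0),\qquad \operatorname{div}Z(t_\varepsilon)\rightharpoonup0 .
$$

*Convergence of the kinetic energy.* Put $W=Z(t_\varepsilon)-\mathcal B\operatorname{div}Z(t_\varepsilon)\in\mathbf V$. Since $\mathcal B$ is compact into $L^2$, we have $W-Z(t_\varepsilon)\to0$ in $L^2$. By (4.6),
$$
|(m(t_\varepsilon)-m(0),W)|\le Ct_\varepsilon^{1/2}\|\nabla W\|_2\le Ct_\varepsilon^{1/2}(1+G(t_\varepsilon))^{1/2}\to0 .
$$
Since $m(0)\to\bar m(0)$ strongly in $L^2$,
$$
\int\rho|Z|^2(t_\varepsilon)=(m(0),W)+o(1)\to\int\bar\rho(0)|\bar Z(0)|^2 .
$$
Together with (4.5), this proves the lemma. $\square$

### 4.3. No acoustic energy is created later

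Define
$$
D_\varepsilon=\int\Big(\frac12\rho|Y|^2+\frac{(q-\bar q)^2}{2\gamma}\Big).
$$
By (4.2) and (4.4), for almost every $t>0$,
$$
D_\varepsilon(t)=E(t)-e(t)-\frac{|\Omega|\bar q^2}{2\gamma}+o(1).
$$
Fix such a $t$. In this subsection $\iint$ is taken over $(t_\varepsilon,t)\times\Omega$, and $\simeq$ means equality up to $o(1)$.

Identity (3.15) can be written as
$$
E'=\langle F,Z\rangle-\frac12\int\rho_t|Z|^2-\beta\int q^2d+o(1)\qquad\text{in }L^1(0,T_0).
$$
By (4.5) and the weak convergence of $F$ and $\rho_t$,
$$
e(t)-e(0)\simeq\int_{t_\varepsilon}^t\Big(\langle F,\bar Z\rangle-\frac12\int\rho_t|\bar Z|^2\Big).
$$
Subtract, and use $\rho_t=-\operatorname{div}(\rho u)$ and Lemma 4.3. This gives
$$
D_\varepsilon(t)+I_1+I_2+I_3+\beta I_4\le o(1), \tag{4.8}
$$
where
$$
\begin{aligned}
I_1&=\iint\mathbb S(u):\nabla Y, & I_2&=\iint\rho Y\cdot\big(u\cdot\nabla(\bar Z+U)\big),\\
I_3&=\iint\rho U_t\cdot Y, & I_4&=\iint q^2d .
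\end{aligned}
$$
Also put
$$
\mathcal Q=\int_{t_\varepsilon}^t(1+\|\bar u\|_6)\,\|Y\|_2^{1/2}\|\nabla Y\|_2^{3/2}.
$$

**The terms $I_1$ and $I_2$.** By (4.3),
$$
I_1\simeq\iint\mathbb S(Y):\nabla Y\ge\mu\iint|\nabla Y|^2,\qquad I_2\simeq\iint\bar\rho Y\cdot(Y\cdot\nabla\bar u).
$$
In the last integral, integrate by parts and use that $\nabla\bar\rho$ is bounded. This gives $|I_2|\le C\mathcal Q+o(1)$.

**The term $I_3$.** Write $U_t=\frac\kappa{c_p}\nabla\theta_t+\ell_t$. The lifting $\ell_t$ is bounded in $L^2\mathbf H$, so its contribution tends to zero by (4.4). By (3.1), Lemma 4.1 and (4.3),
$$
\theta_t=\bar\theta_t-c_v^{-1}\bar\theta\operatorname{div}Y-Y\cdot\nabla\bar\theta+o(1)\qquad\text{in }L^2_{t,x}.
$$
Therefore
$$
I_3\simeq-\frac\kappa{c_p}\iint\theta_t\operatorname{div}(\bar\rho Y)\simeq\frac\kappa{c_p}\iint\big(c_v^{-1}\bar\theta\operatorname{div}Y+Y\cdot\nabla\bar\theta\big)\big(\bar\rho\operatorname{div}Y+Y\cdot\nabla\bar\rho\big).
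$$
The coefficient of $(\operatorname{div}Y)^2$ is positive. By Young's inequality, $I_3\ge-C\iint|Y|^2-o(1)$.

**The term $I_4$.** Testing the first equation in (3.1) with $2qu$ gives
$$
\int q^2d=\frac{\rm d}{{\rm d}t}\int(p-1)\rho|u|^2-\int\rho\dot p|u|^2+2\varepsilon\int\mathbb S(u):\nabla(qu).
$$
By (3.5) and (3.6), the first and last terms contribute $o(1)$. By (4.1) and (4.3),
$$
I_4\simeq\gamma\iint\bar\rho\,(\operatorname{div}Y)\,(2\bar u\cdot Y+|Y|^2).
$$
The function $\operatorname{div}Y=\operatorname{div}Z$ is bounded in $L^\infty L^2$, and $\|Y\|_4^2\le C\|Y\|_2^{1/2}\|\nabla Y\|_2^{3/2}$. Hence $|I_4|\le C\mathcal Q+o(1)$.

**Conclusion.** Insert these bounds in (4.8) and apply Young's inequality to $\mathcal Q$:
$$
D_\varepsilon(t)+\frac\mu2\int_{t_\varepsilon}^t\|\nabla Y\|_2^2\le o(1)+C\int_0^t(1+\|\bar u\|_6^4)\,D_\varepsilon. \tag{4.9}
$$
The functions $D_\varepsilon$ are uniformly bounded. By Fatou's lemma, $D=\limsup D_\varepsilon$ satisfies $D(t)\le C\int_0^t(1+\|\bar u\|_6^4)D$ almost everywhere. Gronwall's lemma gives $D=0$.

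By dominated convergence, $(u,q)\to(\bar u,\bar q)$ in $L^2_{t,x}$, and then (4.9) gives (1.4). We can now pass to the limit in the momentum equation, tested with solenoidal fields in $C_c^\infty([0,T_0)\times\Omega)$. This yields the second line of (1.2) and its initial condition. $\square$

## 5. Proof of Proposition 3

Let $\mathcal T_k$ be the set of $\theta\in\mathcal T$ that have a no-slip mode with $\Lambda\le k$. It is closed, by compactness of normalized mean-zero eigenfunctions. By Baire's theorem, it suffices to show that $\mathcal T_k$ contains no nonempty open set $\mathcal O$. Suppose that it does.

**A smooth family of modes.** Shrink $\mathcal O$ so that some fixed $k'>k$ is never an eigenvalue and the total multiplicity below $k'$ is constant. The number of distinct eigenvalues in $(0,k')$ is bounded and lower semicontinuous. Restrict to a small neighbourhood of a point where this number is maximal. There the multiplicities are constant, so these eigenvalues and their Riesz projections $P_j(\theta)$ on $H^1$ depend smoothly on $\theta$.

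Compose $P_j(\theta)$ with the trace, taken modulo locally constant functions. The rank of this map is also bounded and lower semicontinuous. After shrinking $\mathcal O$ again, all these ranks are constant. Since $\mathcal O\subset\mathcal T_k$, one of them is smaller than the corresponding multiplicity. So there is locally a smooth family $\phi_\theta$ of no-slip modes, with eigenvalues $\Lambda_\theta$.

**Differentiation.** Fix $\theta$, and write $\phi=\phi_\theta$ and $\Lambda=\Lambda_\theta$. Choose $0\ne g\in C^\infty(\partial\Omega)$ orthogonal to the locally constant functions and to the traces of the $\Lambda$-eigenspace. By the Fredholm alternative, there is $\zeta$, orthogonal to that eigenspace, with
$$
-\operatorname{div}(\theta\nabla\zeta)=\Lambda\zeta,\qquad \theta\,\partial_n\zeta=g .
$$
Differentiate the weak eigenvalue equation in a direction $\theta'\in C_c^\infty(\Omega)$, and test with $\zeta$. The derivative $\phi'$ has locally constant trace, so
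$$
0=\int_{\partial\Omega}g\phi'=\int(\theta\nabla\phi'\cdot\nabla\zeta-\Lambda\phi'\zeta)=-\int\theta'\,\nabla\phi\cdot\nabla\zeta .
$$
Hence $\nabla\phi\cdot\nabla\zeta=0$ in $\Omega$.

**Contradiction.** Since $\theta\in C^{1,1/2}$, Schauder theory gives $\phi,\zeta\in C^2(\bar\Omega)$. On $\partial\Omega$ we have $\nabla\phi=0$. Also $\phi\ne0$ there. Otherwise $\phi$ would have zero Cauchy data on a boundary component, and it would vanish by unique continuation.

Thus on $\partial\Omega$ we have $\nabla^2\phi=(\Delta\phi)\,n\otimes n$ with $\Delta\phi=-\Lambda\phi/\theta\ne0$. For $x\in\partial\Omega$ this gives $\nabla\phi(x-hn)=-h\Delta\phi(x)\,n+o(h)$. Dividing $\nabla\phi\cdot\nabla\zeta=0$ by $h$ and letting $h\to0$ gives $\partial_n\zeta=0$. So $g=0$, a contradiction. $\square$

## 6. Proof of Theorem 4

In Sections 3 and 4, put $\rho_*=\bar\rho=\theta^{\rm in}=1$ and $U=\ell=\Phi=0$, and omit the temperature equation. The first identity in (3.2) becomes $\dot p=-\gamma pd$. Hence (3.14) and (3.15) hold with $Z=u$. Steps 1, 2, 5 and 8 are unchanged, and Step 4 is not needed. The other steps change as follows.

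* In Step 3, use $d=-\dot\sigma/\gamma$.
* In Step 6, only the momentum identity is needed. Replace (3.18) by
$$
\int\dot p\,\dot d=-\frac\gamma2\frac{\rm d}{{\rm d}t}\int pd^2+\frac{\gamma(1-\gamma)}2\int pd^3 ,
$$
whose last term is controlled by Step 3.
* In Step 7, equation (3.20) becomes $\varepsilon^2\dot s+\gamma Ks=\gamma g$. Apply Lemma 2.2 with $L/\gamma$ in place of $L$, and take $\vartheta=0$ and $\eta=\varepsilon s=\gamma\log\rho$.

In Section 4, (4.2) follows from conservation of mass and $\rho=1+\varepsilon q/\gamma+O(\varepsilon^2q^2)$. Lemma 4.1 is not needed, and $I_3=0$. The rest of the argument is the same. $\square$
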